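\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\aA}{{\mathcal A}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\tilde}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\CS}{CS}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{Rigid Matrix Equations and\\
the Number of Chern-Simons Invariants\\ of a Three-Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
The flat $SU(N)$-connections on a closed oriented three-manifold have only
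finitely many Chern-Simons invariants. We study how this number grows with $N$,
the manifold being fixed.

If the manifold is hyperbolic, or more generally has positive simplicial volume,
we prove that the logarithm of this number has exact order $N^2$. The same holds
for the number of connected components of the representation varieties in $SU(N)$
and $SL_N(\cc)$. For all other three-manifolds, the logarithm of the number of
invariants is $O(N\log N)$.

The lower bound comes from a single manifold which carries, in rank $O(n)$, flat
connections whose invariants approximate an arithmetic progression of length
$2^{n^2}$.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\subsubsection*{Flat connections of large rank}

Let $M$ be a closed connected oriented three-manifold. An $SU(N)$-connection $A$
on $M$ has a Chern-Simons invariant
$$\cs(A)=\frac1{8\pi^2}\int_M\tr\big(A\wedge dA+\tfrac23A\wedge A\wedge A\big)
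\in\rr/\zz\,.$$
Denote by $\CS_N(M)\subset\rr/\zz$ the set of invariants of flat connections. This
is the set of critical values of $\cs$. The following is known about it.

\smallskip\noindent
$\bullet$ It is finite, because $\cs$ is constant on the connected components of
the real algebraic set $\Hom(\pi_1M,SU(N))$, see \cite{CS}.

\smallskip\noindent
$\bullet$ For $N=2$ it has been computed for Seifert homology spheres \cite{FS},
and for many surgeries and graph manifolds \cite{KK,Au}. Seifert manifolds were
treated in every rank in \cite{Ni}. For hyperbolic manifolds there are
computations of the complex invariant in small rank \cite{GTZ}.

\smallskip\noindent
$\bullet$ A manifold of positive simplicial volume virtually dominates every other
three-manifold \cite{Sun1,Sun2}. By inducing representations from finite covers,
one deduces that $\#\CS_N(M)$ tends to infinity for such $M$. This argument, by
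itself, does not determine the rate.

\smallskip
So the question remains how large the finite set $\CS_N(M)$ is. B\'ezout-type
estimates give the upper bound $e^{CN^2}$. In the arithmetic counterpart of a
fibered three-manifold, the exponent $N^2$ does occur: on a curve of genus $g\geq2$
over ${\mathbb F}_q$, the count of irreducible rank $N$ local systems fixed by
Frobenius has leading term $q^{(g-1)N^2+1}$, see \cite{Yu}. For three-manifolds we
know of no printed conjecture, and of no earlier lower bound which is
superexponential in $N$.

\subsubsection*{The growth rate}

Write $\|M\|$ for the simplicial volume. We prove that if $\|M\|>0$, for example if
$M$ is hyperbolic, there are constants $c,C>0$ such that
\begin{equation}\label{growth}
e^{cN^2}\leq\#\CS_N(M)\leq\#\pi_0\Hom\big(\pi_1M,SU(N)\big)\leq e^{CN^2}\,,
\end{equation}
for all large $N$. The number of connected components of $\Hom(\pi_1M,SL_N(\cc))$
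obeys the same bounds. Moreover, $\CS_N(M)$ contains a non-zero element at distance
at most $\exp(-e^{cN})$ from $0$.

If $\|M\|=0$, we prove that
\begin{equation}\label{slow}
\#\CS_N(M)\leq N^{CN}\,.
\end{equation}
Thus the growth of $\CS_N(M)$ detects whether the geometric decomposition of $M$
has a hyperbolic piece. We do not show that $N^{-2}\log\#\CS_N(M)$ converges, and
we do not claim that (\ref{slow}) is sharp.

\subsubsection*{An example}

The origin of the many values can be seen on the torus $T^3=\rr^3/\zz^3$. Let
$a_1,a_2,a_3$ be skew-Hermitian matrices of small size $\eps$, and consider the
connection $A=\sum a_i\,dx_i$. Its curvature has size $\eps^2$. Its Chern-Simons
integral is a non-zero constant times
$$\tr\big(a_1[a_2,a_3]\big)\,,$$
which has size $\eps^3$.

Now suppose that $A$ extends, with curvature $O(\eps^2)$, over a cobordism from
$T^3$ to a manifold $M_0$. The invariants at the two ends differ by a Chern-Weil
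integral, which is $O(\eps^4)$. Suppose also that the connection on $M_0$ has no
infinitesimal deformations. In dimension three, obstructions are dual to
deformations, so it has no obstructions either, and a change of size $O(\eps^2)$
makes it flat. Again the invariant moves only by $O(\eps^4)$. So the cubic term
survives, as the leading term of the invariant of a \emph{flat} connection on $M_0$.

For this to be useful, the matrices $a_i$ have to be pinned down by a fixed finite
list of relations, and this list must leave $2^{n^2}$ possibilities for the cubic
term, in rank $O(n)$.

\subsubsection*{Storing $n^2$ bits}

The equation $x^2=x$, imposed on every entry of an $n\times n$ matrix, has
$2^{n^2}$ isolated solutions. But it is not an equation in the matrix ring. In
Section~\ref{sec1} we show that the entrywise product can be imitated by ordinary
matrix products, if the entries are weighted by Gaussian factors. This gives one
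system of matrix equations with $2^{n^2}$ rigid solutions in every large size $n$.

In Section~\ref{sec2} we turn the system into a group, and the group into a
three-manifold $M_0$. In Section~\ref{sec3} we evaluate the invariants. The result
is that on $M_0$ the number $\nu$ can be read off from the invariant of a flat
connection, for every integer $0\leq\nu<2^{n^2}$. In Section~\ref{sec4} we deduce
(\ref{growth}) and prove (\ref{slow}).

\subsubsection*{Related techniques}

Several ingredients are adapted from earlier work. Expressing equations by
incidences goes back to von Staudt. Kapovich and Millson expressed incidences by
commuting involutions \cite{KM1}, and proved universality theorems for
representations of three-manifold groups \cite{KM2}. There the target group is
fixed and the manifold varies, whereas here it is the other way around. The
identity behind our Gaussian weights is the one in Bluestein's algorithm \cite{Bl},
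and repeated squaring is a standard way of producing very small numbers. The
language of moderate and negligible families is Colombeau's \cite{Co}. The duality
between deformations and obstructions of flat connections is classical, see
\cite{Ta}. The correction of approximate representations by means of $H^2$ follows
\cite{DGLT}, and the passage to almost flat bundles follows \cite{CGM}. Virtual
domination and induction were used to study volumes of representations in
\cite{DLSW}.

\subsubsection*{Conventions}

Manifolds are smooth, compact and oriented. Matrices carry the Hilbert-Schmidt
norm, unless we say otherwise. Rows and columns of $n\times n$ matrices are numbered
from $0$ to $n-1$, and scalars are identified with scalar matrices.

It is convenient to allow $U(N)$-connections. For a unitary connection $A$ on a
closed three-manifold, let $\xi(A)\in\rr/\zz$ be the Cheeger-Simons invariant of the
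integral class $c_1^2-2c_2$. We use the following standard properties \cite{CS}.

(i) On a trivialized bundle,
$\xi(A)=-\frac1{4\pi^2}\int\tr(A\wedge dA+\frac23A\wedge A\wedge A)$. In particular,
$\xi=-2\cs$ for $SU(N)$-connections.

(ii) If $A$ is a connection with curvature $F$ on a four-manifold $W$, then
$\xi(A|_{\partial W})=-\frac1{4\pi^2}\int_W\tr(F\wedge F)$ modulo $\zz$. Along a path
of connections, $\dot\xi=-\frac1{2\pi^2}\int\tr(\dot A\wedge F)$.

(iii) The invariant $\xi$ is additive on direct sums and unchanged by complex
conjugation. Pulling back a flat bundle by a map of degree $e$ multiplies $\xi$ by
$e$.

\section{Rigid matrix equations}\label{sec1}

\subsection{Moderate and negligible families}

Until the end of Section~\ref{sec3}, a \emph{family} is indexed by the pairs
$(n,b)$, where $n$ is a large integer and $b=(b_{ij})$ is an $n\times n$ matrix of
zeros and ones. We omit the index from the notation, and we discard finitely many
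$n$ whenever this is convenient. Implied constants never depend on $(n,b)$. Put
$$L=\exp(3^n)\,.$$

\begin{defn}
A family of numbers, vectors or linear maps is {\bf moderate}, if its norm is
$O(L^C)$ for some $C$. It is {\bf negligible}, if its norm is $O(L^{-C})$ for every
$C$. We write $O^\ast(\eta)$ for $\eta$ times a moderate family.
\end{defn}

For a family $H$ of finite dimensional Euclidean spaces, let $\ol H$ be the space of
moderate families of vectors, modulo negligible ones. Applied to the complex
$n\times n$ matrices, this gives a $\ast$-algebra, which we call $\aA$. The next
lemma converts exactness over these quotients into an estimate.

\begin{lem}\label{laplace}
Let $d:H_0\to H_1$ and $d':H_1\to H_2$ be moderate, with $d'd$ negligible. The
following are equivalent:

{\rm(a)} the sequence $\ol H_0\to\ol H_1\to\ol H_2$ is exact,

{\rm(b)} for large $n$, the operator $\Delta=dd^\ast+d'^\ast d'$ has a moderate
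inverse,

{\rm(c)} the adjoint sequence $\ol H_2\to\ol H_1\to\ol H_0$ is exact.
\end{lem}
\begin{proof}
By symmetry it suffices to compare (a) and (b). Assume (b), and let $c\in\ol H_1$
satisfy $d'c=0$. Put $e=c-dd^\ast\Delta^{-1}c=d'^\ast d'\Delta^{-1}c$. The first
expression gives $d'e=0$, the second gives $d^\ast e=0$. So $\Delta e=0$, hence
$e=0$, and $c$ is in the image of $d$.

If (b) fails, there is a sequence of indices, with $n$ strictly increasing, along
which the least eigenvalue of $\Delta$ is negligible. Let $c$ be a corresponding
unit eigenvector at these indices, and zero at all others. Then $d'c$ and $d^\ast c$
are negligible. By (a), we have $c=dv$ in $\ol H_1$, so that $\langle c,c\rangle$
differs negligibly from $\langle d^\ast c,v\rangle$. Thus $\langle c,c\rangle$ is
negligible, a contradiction.
\end{proof}

\subsection{Rigid solutions}

A \emph{system} is a finite list of equations, each given by a polynomial with
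integer coefficients in non-commuting unknowns $x_1,x_1^\ast,\ldots,x_r,x_r^\ast$.
A system does not depend on $(n,b)$. A \emph{solution} is a tuple
$X=(X_1,\ldots,X_r)$ of moderate families of $n\times n$ matrices which satisfies
the equations exactly.

Let $\aA[\tau]$ be the ring of dual numbers over $\aA$, with $\tau^2=0$ and
$\tau^\ast=\tau$.

\begin{defn}
A {\bf deformation} of a solution $X$ is a tuple $X+\tau\dot X$ satisfying the
equations in $\aA[\tau]$. We call $X$ {\bf rigid}, if for every deformation there is
$B\in\aA$ with $B^\ast=-B$ and $\dot X_i=[B,X_i]$, for all $i$.
\end{defn}

Let $S$ be the shift matrix, with entries $S_{j+1,j}=1$ and all other entries zero,
and let $D=\diag(0,1,\ldots,n-1)$. Then $P=1-SS^\ast$ and $P'=1-S^\ast S$ are the
projections onto the first and the last coordinate.

\begin{lem}\label{shift}
The pair $(S,D)$ is a rigid solution of
$$D^\ast=D\,,\quad DS=S(D+1)\,,\quad SS^\ast S=S\,,\quad D(1-SS^\ast)=0\,.$$
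\end{lem}
\begin{proof}
We only divide entries by non-zero integers and form sums of at most $n$ entries.
These operations make sense in $\aA$.

The matrix $\dot D$ is Hermitian. Subtracting the deformation given by
$B_{ij}=\dot D_{ij}/(j-i)$ for $i\neq j$, and $B_{ii}=0$, we may assume it diagonal.
The second equation now gives
$$(i-j-1)\dot S_{ij}+(\dot D_{ii}-\dot D_{jj})S_{ij}=0\,.$$
So $\dot D$ is a scalar, and $\dot S$ is supported on the entries $(j+1,j)$. By the
third equation these entries are purely imaginary. We remove them using the diagonal
matrix $B$ with $B_{jj}=\sum_{i<j}\dot S_{i+1,i}$, which commutes with $D$. The last
equation then reads $\dot DP=0$, whence $\dot D=0$.
\end{proof}

\begin{lem}\label{extend}
Let $X$ be a rigid solution. Add new unknowns $z$ and new equations $g(x,z)=0$ to the
system, and let $(X,Z)$ be a solution of the enlarged system. If the partial
derivative $\partial g/\partial z$ at $(X,Z)$ is injective over $\aA$, then $(X,Z)$
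is rigid.
\end{lem}
\begin{proof}
For skew-Hermitian $B$, the tuple $([B,X],[B,Z])$ is a deformation of $(X,Z)$. After
subtracting one of these from a given deformation, we have $\dot X=0$. Then
$\dot Z$ lies in the kernel of $\partial g/\partial z$.
\end{proof}

The hypothesis holds whenever $\partial g/\partial z$ has a moderate inverse.

\begin{defn}
A family of matrices is {\bf definable}, if it occurs in a solution obtained from
$(S,D)$ by finitely many applications of Lemma~\ref{extend}.
\end{defn}

Two such sequences of extensions can be carried out one after the other. So any
finitely many definable families occur in a single rigid solution.

Call a family of positive numbers $\lambda$ \emph{tame}, if
$\log\lambda=O(n^C2^n)$ for some $C$. Tame families are moderate, and they are closed
under products, inverses and $n$-th powers.

\begin{lem}\label{closure}
{\rm(a)} Integer polynomials in definable families and their adjoints are definable.
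So is the inverse of a definable family, if it is moderate.

\noindent{\rm(b)} The last diagonal entry of a definable diagonal matrix is a
definable scalar.

\noindent{\rm(c)} If $\lambda$ is a definable scalar with $0<\lambda\leq\frac12$,
then $\lambda^{2^{n-1}}$ is definable.

\noindent{\rm(d)} If $\lambda$ is a definable tame scalar, then $\lambda^n$ and the
matrices
$$G(\lambda)=\diag(\lambda^i)\,,\qquad H(\lambda)=\diag(\lambda^{i^2})\,,\qquad
\Omega(\lambda)=(\lambda^{ij})$$
are definable.
\end{lem}
\begin{proof}
(a) Use the equations $Z=f(X)$ and $ZA=1$.

(b) For diagonal $A$, this scalar solves $Z=S^\ast ZS+P'A$. The derivative with
respect to $Z$ has the form $1-T$, where $T^n=0$ and $T$ has operator norm at
most~$1$. Its inverse has operator norm at most $n$.

(c) The matrix $\diag(\lambda^{2^i})$ solves $Z=SZ^2S^\ast+\lambda P$. The derivative
has the same form, with $T(\dot Z)=S(Z\dot Z+\dot ZZ)S^\ast$. Now apply (b).

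(d) The three matrices solve, respectively,
\begin{gather*}
Z=\lambda SZS^\ast+P\,,\qquad Z=\lambda SG(\lambda^2)ZS^\ast+P\,,\\
Z=G(\lambda)ZS^\ast+(1-S)^{-1}P\,.
\end{gather*}
In each case the derivative is $\dot Z\mapsto\dot Z-A\dot ZS^\ast$, where $\|A\|$ has
a tame upper bound. The inverse $\dot Z\mapsto\sum_{k<n}A^k\dot Z(S^\ast)^k$ is
moderate. Finally, $\lambda^n$ is the last entry of $\lambda G(\lambda)$.
\end{proof}

Applying (c) twice, starting from $\frac12$, we get two definable scalars
$$t=2^{-2^{n-1}}\qquad\text{and}\qquad\eps=2^{-4^{n-1}}\,.$$
Note that $t$ is tame, whereas $\eps$ is negligible.

\subsection{The entrywise product}

For $s\in\{0,n\}$ put $A_s=\diag(t^{i^2-2si})$ and $B_s=\diag(t^{(i+s)^2})$. These
are definable, because $A_s=H(t)G(t^{-2s})$ and $B_s=t^{s^2}H(t)G(t^{2s})$. Define
$$X\star Y=A_0XB_0YA_0+A_nXB_nYA_n\,.$$
Let us write $X_{ij}=t^{-2ij}x_{ij}$ and $Y_{ij}=t^{-2ij}y_{ij}$. Completing the
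square in the exponent gives
\begin{equation}\label{gauss}
t^{2ik}(X\star Y)_{ik}=\sum_{s\in\{0,n\}}\sum_{j=0}^{n-1}
t^{(j+s-i-k)^2}x_{ij}\,y_{jk}\,.
\end{equation}
Here $j+s$ takes each of the values $0,\ldots,2n-1$ once. So exactly one term has
coefficient $1$, namely the one with $j\equiv i+k$ modulo $n$. The other
coefficients add up to at most $3t$.

Let
$$\nu(b)=\sum_{i,j}b_{ij}\,2^{ni+j}\,.$$
As $b$ varies, $\nu(b)$ runs through the integers from $0$ to $2^{n^2}-1$.

\begin{prop}\label{bits}
There is a definable family $R$ of real matrices such that $\tr R=\nu(b)+o(1)$, as
$n\to\infty$, uniformly in $b$.
\end{prop}
\begin{proof}
The matrix $\Omega=\Omega(t^{-2})$ is the one for which all $x_{ij}$ equal $1$.
Consider the two equations
$$X\star\Omega=\Omega\star Y\,,\qquad X\star Y=X\star\Omega\,.$$
Reading indices modulo $n$, put $u_{ik}=x_{i,i+k}$ and $v_{ik}=y_{i+k,k}$. This is
just a renumbering of the unknowns. By (\ref{gauss}), the equations take the form
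$\Psi_0+\Psi_1=0$, where
$$\Psi_0(u,v)_{ik}=(u_{ik}-v_{ik},\;u_{ik}v_{ik}-u_{ik})\,.$$
In the supremum norm, $\Psi_1$ and its derivative are $O(t)$ on the ball of
radius~$2$.

The point given by $u_{ik}=v_{ik}=b_{i,i+k}$ is a zero of $\Psi_0$. The Jacobian $J$
of $\Psi_0$ at this point is a direct sum of blocks
$$\begin{pmatrix}1&-1\\ \beta-1&\beta\end{pmatrix}\,,\qquad\beta\in\{0,1\}\,,$$
of determinant $\pm1$. Hence $w\mapsto w-J^{-1}(\Psi_0+\Psi_1)(w)$ is a contraction
of a real ball of radius $O(t)$ about this point. Its fixed point is a solution
$(X,Y)$ with $x_{ij}=b_{ij}+O(t)$. The Jacobian at the fixed point is $J+O(t)$, and
has bounded inverse. The factors $t^{\pm2ij}$ are uniformly moderate, so
Lemma~\ref{extend} applies, and $X$ is definable.

Put $R=X\,G(2)\,\Omega(t^2)\,G(2^n)$. Then
$$\tr R=\sum_{i,j}x_{ij}\,2^{ni+j}=\nu(b)+O(2^{n^2}t)\,,$$
and $2^{n^2}t$ tends to zero.
\end{proof}

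\section{From equations to a three-manifold}\label{sec2}

\subsection{A group generated by reflections}

Fix a system with a rigid solution $X$, such that three of the unknowns, called
$y_1,y_2,y_3$, take the values $\eps$, $\eps$ and $\eps R$. By a \emph{symbol} we
mean one of $0$, $\pm1$, $\pm x_i$, $\pm x_i^\ast$. We introduce further unknowns for
monomials, which preserves rigidity by Lemma~\ref{extend}. Repeating terms and
padding with zeros, we may then assume that every equation has the form
\begin{equation}\label{quadratic}
\alpha_3\beta_3+\ldots+\alpha_h\beta_h=0\,,
\end{equation}
for symbols $\alpha_k,\beta_k$ and one fixed $h\geq3$.

A \emph{column} is an $h$-tuple $u$ of symbols, at least one of which is $\pm1$. We
write $e_1,\ldots,e_h$ for the standard columns. Evaluating at $X$ turns a column
into an $hn\times n$ matrix, which we also denote by $u$. It satisfies
$u^\ast u\geq1$. Let $\Pi_u=u(u^\ast u)^{-1}u^\ast$ be the orthogonal projection onto
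its image. The finite group $\Phi$ of signed $h\times h$ permutation matrices acts on
the set of columns.

\begin{defn}
Let $\Gamma$ be the group generated by $\Phi$ and one involution $s_u$ for each
column $u$, subject to the following relations:

(i) $\phi s_u\phi^{-1}=s_{\phi u}$, for $\phi\in\Phi$,

(ii) $s_{e_1}=\diag(-1,1,\ldots,1)\in\Phi$,

(iii) $s_us_v=s_vs_u$, whenever the family of matrices $u^\ast v$ is identically
zero.
\end{defn}

This is a finitely presented group, independent of $(n,b)$. We have a family of
representations
$$\rho:\Gamma\longrightarrow U(hn)\,,\qquad\rho(\phi)=\phi\otimes1\,,\qquad
\rho(s_u)=1-2\Pi_u\,.$$
Let $V=\ol{{\mathfrak u}(hn)}$ be the space of skew-Hermitian $h\times h$ matrices
over $\aA$. It is a $\Gamma$-module via $\Ad\rho$. It carries the invariant pairing
$\langle v,w\rangle=\tr(v^\ast w)$, with values in $\ol\rr$.

\begin{prop}\label{grouprigid}
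We have $H^1(\Gamma,V)=0$.
\end{prop}
\begin{proof}
A cocycle $c$ defines a homomorphism $\tilde\rho=(1+\tau c)\rho$ to the unitary
$h\times h$ matrices over $\aA[\tau]$. As $\Phi$ is finite, we may assume that $c$
vanishes on $\Phi$. Write $\tilde\rho(s_u)=1-2\tilde\Pi_u$. Then $\tilde\Pi_u$ is a
self-adjoint idempotent lifting $\Pi_u$. We will twice use that an idempotent
divisible by $\tau$ is zero.

Suppose that $u_a=1$. Dividing $\tilde\Pi_uu$ on the right by its $a$-th entry, we
get a lift $\tilde u$ of $u$ in the image of $\tilde\Pi_u$, with $\tilde u_a=1$. The
idempotent $\tilde\Pi_u-\tilde u(\tilde u^\ast\tilde u)^{-1}\tilde u^\ast$ is
divisible by $\tau$. So $\tilde u$ spans the image of $\tilde\Pi_u$, and is the only
element of this image with $a$-th entry $1$. If $u$ and $v$ are as in (iii), then
$\tilde\Pi_u\tilde\Pi_v$ is an idempotent divisible by $\tau$, and so
\begin{equation}\label{orth}
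\tilde u^\ast\tilde v=0\,.
\end{equation}

By (i) and (ii), we have $\tilde e_k=e_k$. By (\ref{orth}), an entry of $u$ which is
the symbol $0$ therefore remains zero in $\tilde u$. So for every symbol $y$, the
lift of $e_1+ye_2$, normalized in the first entry, has the form $e_1+\tilde ye_2$.
This defines $\tilde y\in\aA[\tau]$. By (i), the lift of $e_a+ye_k$, normalized in
the $a$-th entry, is $e_a+\tilde ye_k$, and $\tilde{-y}=-\tilde y$. We have
$\tilde0=0$. The two normalizations of the lift of $e_1+e_2$ span the same module, so
that $\tilde1{}^2=1$, and hence $\tilde1=1$.

Now let $u$ be any column with $u_a=1$ and $u_k=y$, where $k\neq a$. It is orthogonal
to $e_k-y^\ast e_a$. So (\ref{orth}) gives $\tilde u_k=(\tilde{y^\ast})^\ast$. The
special case $u=e_a+ye_k$ shows that $\tilde{y^\ast}=\tilde y^\ast$. Consequently,
$\tilde u_k=\tilde y$ in general. In other words, all columns are lifted symbol by
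symbol.

Apply (\ref{orth}) to $u=(1,0,\alpha_3^\ast,\ldots,\alpha_h^\ast)$ and
$v=(0,1,\beta_3,\ldots,\beta_h)$. We find that the $\tilde x_i$ satisfy
(\ref{quadratic}), so they form a deformation of $X$. As $X$ is rigid,
$\tilde x_i=(1+\tau B)X_i(1-\tau B)$ for a skew-Hermitian $B$. The matrix
$1\otimes(1+\tau B)$ commutes with $\Phi$, and it conjugates $\Pi_u$ to $\tilde\Pi_u$
whenever $u$ has an entry $1$. By (i), it conjugates $\rho$ to $\tilde\rho$. Thus $c$
is a coboundary.
\end{proof}

\subsubsection*{Three small elements}

Consider the following elements of $\Gamma$:
$$g_1=s_{e_1+y_1e_2}\,s_{e_1}\,,\qquad g_2=s_{e_2+y_2e_3}\,s_{e_2}\,,\qquad
g_3=s_{e_3+y_3e_1}\,s_{e_3}\,.$$

\begin{lem}\label{cubic}
We have $\rho(g_i)=1+a_i+O^\ast(\eps^2)$, where the $a_i$ are skew-Hermitian,
$a_i=O^\ast(\eps)$, and
$$\tr\big(a_1[a_2,a_3]\big)=-16\,\eps^3\tr R\,.$$
In particular, $g_1$, $g_2$ and $g_3$ act trivially on $V$.
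\end{lem}
\begin{proof}
Let $E_{jk}$ be the $h\times h$ matrix units. Expanding $\Pi_u$ to first order gives
\begin{gather*}
a_1=2\eps(E_{21}-E_{12})\otimes1\,,\qquad a_2=2\eps(E_{32}-E_{23})\otimes1\,,\\
a_3=2\eps(E_{13}\otimes R-E_{31}\otimes R^\ast)\,.
\end{gather*}
So $\tr(a_1a_2a_3)=-8\eps^3\tr R^\ast$ and $\tr(a_1a_3a_2)=8\eps^3\tr R$. The matrix
$R$ is real.
\end{proof}

\subsection{Surgery}

Choose a finite presentation
$\Gamma=\langle g_1,\ldots,g_m\mid r_1,\ldots,r_l\rangle$ whose first three
generators are the elements above. Let
$$Y=T^3\mathbin{\#}(m-3)(S^1\times S^2)\,.$$
Its fundamental group is the free product of $\zz^3$, with basis $g_1,g_2,g_3$, and
the free group on $g_4,\ldots,g_m$. By Lemma~\ref{cubic}, it acts on $V$.

Choose a link in $Y$ whose components represent $r_1,\ldots,r_l$, and let $Y^\circ$
be its exterior. On the $j$-th boundary torus choose a meridian $\mu_j$ and a
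longitude $\lambda_j$. We base them so that $\lambda_j$ maps to $r_j\in\pi_1Y$, and
orient $\mu_j$ so that $(\mu_j,\lambda_j)$ gives the boundary orientation. Choose
lifts $g_i'\in\pi_1Y^\circ$ of the $g_i$. Then
$$\lambda_j=r_j(g_1',\ldots,g_m')\,\gamma_j\,,$$
where $\gamma_j$ is a product of conjugates of the $\mu_i^{\pm1}$. Let $\ell$ be the
total number of factors in these products, and fix an integer $k>\ell$.

\begin{defn}
Let $M_0$ be the closed manifold obtained from $Y^\circ$ by Dehn filling along the
curves $\lambda_j\mu_j^k$.
\end{defn}

This is an integral surgery on $Y$. Attaching $m-3$ one-handles and $l$ two-handles
to $T^3\times[0,1]$, we obtain a cobordism $W$ from $T^3$ to $M_0$, with
$$\pi_1W=\big\langle g_1,\ldots,g_m\mid
r_1,\ldots,r_l,\,[g_1,g_2],\,[g_2,g_3],\,[g_3,g_1]\big\rangle\,.$$
Thus $V$ is a local system on $W$, and hence on $M_0$. The matrices $\rho(g_i)$
satisfy the relations of $\pi_1W$ up to $O^\ast(\eps^2)$.

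\begin{prop}\label{manifoldrigid}
We have $H^1(M_0,V)=0$.
\end{prop}
\begin{proof}
Let $c$ be a cocycle on $\pi_1M_0$, which we pull back to $\pi_1Y^\circ$. Put
$p_j=c(\mu_j)$. Both $\mu_j$ and $\lambda_j$ act trivially on $V$, so the filling
relation gives $c(\lambda_j)=-kp_j$.

Since $\zz^3$ acts trivially, there is a cocycle $c_0$ on $\pi_1Y$ with
$c_0(g_i)=c(g_i')$, for all $i$. We pull it back to $\pi_1Y^\circ$, too. Then
\begin{equation}\label{longitude}
-kp_j=c_0(\lambda_j)+c(\gamma_j)\,.
\end{equation}
Here $c(\gamma_j)$ is a sum of unitary conjugates of the $\pm p_i$, one for each
factor of $\gamma_j$.

The cup product of $c$ and $c_0$ is a class in $H^2(Y^\circ,\ol\rr)$, and so it
vanishes on the fundamental class of $\partial Y^\circ$. As $c_0(\mu_j)=0$, this says
that $\sum_j\langle p_j,c_0(\lambda_j)\rangle=0$. Pair (\ref{longitude}) with $p_j$
and sum over $j$. For any representatives of the $p_j$ we get, up to negligible
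terms,
$$k\sum_j\|p_j\|^2=-\sum_j\langle p_j,c(\gamma_j)\rangle\leq\ell\sum_j\|p_j\|^2\,.$$
As $k>\ell$, all $p_j$ vanish in $V$.

So $c$ descends to $\pi_1Y$, where it equals $c_0$. By (\ref{longitude}), we have
$c_0(r_j)=0$. Therefore the values $c_0(g_i)$ define a cocycle on $\Gamma$. It is a
coboundary by Proposition~\ref{grouprigid}, and hence so is $c$.
\end{proof}

\subsection{Vanishing of obstructions}

Give $M_0$ the cell structure of a Heegaard splitting. The two-skeleton gives a
presentation $\pi_1M_0=\langle z_1,\ldots,z_q\mid w_1,\ldots,w_q\rangle$. The
three-cell gives an identity
\begin{equation}\label{identity}
\prod_a f_a\,w_{j_a}^{\pm1}f_a^{-1}=1
\end{equation}
in the free group on the $z_i$.

Let $\sigma$ be any homomorphism from this free group to $U(hn)$, and abbreviate
${\mathfrak u}={\mathfrak u}(hn)$. We have linear maps
$${\mathfrak u}\stackrel{d_0}{\longrightarrow}{\mathfrak u}^q
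\stackrel{d_1}{\longrightarrow}{\mathfrak u}^q
\stackrel{d_2}{\longrightarrow}{\mathfrak u}\,,$$
defined by
$$(d_0v)_i=\Ad\sigma(z_i)v-v\,,\qquad(d_1c)_j=c(w_j)\,,\qquad
d_2\kappa=\sum_a\pm\Ad\sigma(f_a)\kappa_{j_a}\,.$$
In the second formula, $c$ is extended to a cocycle on the free group. The operator
norms of these maps are bounded, and the maps are Lipschitz in $\sigma$, with
constants independent of $n$. The \emph{defect} of $\sigma$ is
$\delta(\sigma)=\max_j\|\sigma(w_j)-1\|$.

Write the image of each $z_i$ in $\pi_1W$ as a word in the $g_j$, and let
$\sigma_0(z_i)$ be the value of $\rho$ on this word. Then
$\delta(\sigma_0)=O^\ast(\eps^2)$. For $\sigma=\sigma_0$, our maps induce the
cellular cochain complex of $M_0$ with coefficients in $V$. As the adjoint of
$\Ad U$ is $\Ad U^{-1}$, their adjoints induce the cellular chain complex.

\begin{cor}\label{unobstructed}
At $\sigma_0$, the operator $\Delta=d_1d_1^\ast+d_2^\ast d_2$ has a moderate inverse.
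\end{cor}
\begin{proof}
By Proposition~\ref{manifoldrigid} and Lemma~\ref{laplace}, we have
$H_1(M_0,V)=0$. By Poincar\'e duality, $H^2(M_0,V)=0$. Now apply Lemma~\ref{laplace}
again.
\end{proof}

\begin{prop}\label{correct}
For large $n$ there are representations $\rho':\pi_1M_0\to U(hn)$ such that
$\rho'(z_i)=\sigma_0(z_i)+O^\ast(\eps^2)$.
\end{prop}
\begin{proof}
We use Newton's method. By Corollary~\ref{unobstructed}, there is a moderate
$\Lambda\geq1$ such that $\Delta^{-1}$ has operator norm at most $\Lambda$, for all
$\sigma$ within distance $\Lambda^{-1}$ of $\sigma_0$. Consider such a $\sigma$, whose
defect $\delta$ is small compared to $\Lambda^{-1}$, and put
$\kappa_j=\log\sigma(w_j)$.

Expanding (\ref{identity}) gives $d_2\kappa=O(\delta^2)$. Also, $d_2d_1=O(\delta)$,
because the corresponding product of matrices vanishes over $\zz[\pi_1M_0]$. Put
$$c=-d_1^\ast\Delta^{-1}\kappa\,,\qquad
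e=\kappa+d_1c=d_2^\ast d_2\Delta^{-1}\kappa\,.$$
Then $c=O(\Lambda\delta)$. The first expression for $e$ gives
$d_2e=O(\Lambda\delta^2)$, and the second gives $d_1^\ast e=O(\Lambda\delta^2)$. Hence
$e=O(\Lambda^2\delta^2)$.

Replace $\sigma(z_i)$ by $\exp(c_i)\sigma(z_i)$. This changes $\kappa$ into
$e+O(\|c\|^2+\delta^2)$. So we have moved $\sigma$ by $O(\Lambda\delta)$, and the new
defect is $O(\Lambda^2\delta^2)$.

Start at $\sigma_0$ and iterate. As $\delta(\sigma_0)$ is negligible, for large $n$
each step at least halves the defect, and the total displacement is
$O(\Lambda\delta(\sigma_0))$. In particular, we stay within $\Lambda^{-1}$ of
$\sigma_0$. The limit has defect zero.
\end{proof}

\begin{rmk}
The Laplacian in degree one also has a moderate inverse at $\sigma_0$, and so it is
invertible at $\rho'$. Thus $H^1(M_0,\Ad\rho')=0$, and the flat connections we have
constructed are non-degenerate.
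\end{rmk}

\section{The main theorem}\label{sec3}

\subsection{Preliminaries on almost flat bundles}

Fix a smooth triangulation of $W$, and smooth functions $\psi_u$, supported in the
open stars of the vertices $u$, with $\sum\psi_u^2=1$.

A \emph{labelling} assigns to each oriented edge $uv$ a matrix $U_{uv}\in U(hn)$,
such that $U_{vu}=U_{uv}^{-1}$. We put $U_{uu}=1$. Consider a family of labellings
such that
\begin{equation}\label{almost}
U_{uv}U_{vw}=U_{uw}+O^\ast(\eps^2)
\end{equation}
on every triangle. Let $Q$ be the function on $W$ whose value is the Hermitian block
matrix $(\psi_u\psi_vU_{uv})_{u,v}$.

\begin{lem}\label{almostflat}
For large $n$, the spectral projection $\Pi$ of $Q$ for the eigenvalues larger than
$\frac12$ is smooth, of rank $hn$, and $\Pi=Q+O^\ast(\eps^2)$ in the $C^2$-norm. The
connection $A=\Pi\circ d$ on its image has curvature $O^\ast(\eps^2)$. If
(\ref{almost}) holds without error term on a boundary component, then $A$ restricts
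there to the flat connection defined by the labelling.
\end{lem}
\begin{proof}
On the open star of $w$, the block column $\phi_w=(\psi_uU_{uw})_u$ is an isometry,
and $\phi_w^\ast d\phi_w=\sum\psi_ud\psi_u=0$. So $\phi_w\phi_w^\ast$ is a projection,
whose image is flat with parallel frame $\phi_w$. By (\ref{almost}), we have
$Q=\phi_w\phi_w^\ast+O^\ast(\eps^2)$ in the $C^2$-norm. Writing $\Pi$ as a contour
integral of the resolvent, we see that $\Pi$ satisfies the same estimate. Hence the
curvature $\Pi\,d\Pi\wedge d\Pi$ is $O^\ast(\eps^2)$. If there is no error term, then
$\Pi=\phi_w\phi_w^\ast$ and $\phi_{w'}=\phi_wU_{ww'}$.
\end{proof}

\begin{lem}\label{torus}
Let $\theta_1,\theta_2,\theta_3$ be simplicial cocycles forming a basis of
$H^1(T^3,\zz)$, and let the $a_i$ be as in Lemma~\ref{cubic}. Suppose that on the
edges of $T^3\subset\partial W$ we have
$$U_{uv}=1+\theta(uv)+O^\ast(\eps^2)\,,\qquad\text{where}\quad
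\theta=\sum_i\theta_i\,a_i\,.$$
Then, with a sign independent of $(n,b)$,
$$\xi(A|_{T^3})=\pm\frac1{2\pi^2}\tr\big(a_1[a_2,a_3]\big)+O^\ast(\eps^4)\,.$$
\end{lem}
\begin{proof}
We work on $T^3$. On the open star of $u$, put $f_u=\sum_v\psi_v^2\,\theta(uv)$. On
overlaps, $f_u-f_v=\theta(uv)$. So the forms $df_u$ glue to a closed form
$\omega=\sum\omega_ia_i$, where the real form $\omega_i$ represents $\pm\theta_i$.

The block column $\phi=(\psi_u\exp f_u)_u$ is a globally defined isometry. It
satisfies $\phi\phi^\ast=Q+O^\ast(\eps^2)$ in the $C^2$-norm, and
$\phi^\ast d\phi=\omega+O^\ast(\eps^2)$ in the $C^1$-norm. Therefore
$\Pi\phi(\phi^\ast\Pi\phi)^{-1/2}$ is a unitary frame for the image of $\Pi$, which
differs from $\phi$ by $O^\ast(\eps^2)$ in the $C^2$-norm. In this frame,
$A=\omega+\eta$, with $\eta=O^\ast(\eps^2)$ in the $C^1$-norm.

We have $d\omega=0$, and $\int\tr(\omega\wedge d\eta)=0$ by Stokes' theorem. As
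$\omega=O^\ast(\eps)$, we are left with
$$\xi(A|_{T^3})=-\frac1{6\pi^2}\int_{T^3}\tr(\omega\wedge\omega\wedge\omega)
+O^\ast(\eps^4)\,.$$
Finally,
$\tr(\omega\wedge\omega\wedge\omega)=
3\tr(a_1[a_2,a_3])\,\omega_1\wedge\omega_2\wedge\omega_3$, and
$\omega_1\wedge\omega_2\wedge\omega_3$ has integral $\pm1$.
\end{proof}

\subsection{The invariants of $M_0$}

\begin{thm}\label{main}
There are a closed connected three-manifold $M_0$ and an integer $h$ with the
following property. For every large $n$ and every integer $0\leq\nu<2^{n^2}$ there is
a flat unitary bundle $E_\nu$ of rank $hn$ on $M_0$, such that
$$\xi(E_\nu)=\frac8{\pi^2}\,\eps^3\big(\nu+o(1)\big)\mod\zz\,,\qquad
\eps=2^{-4^{n-1}}\,.$$
The term $o(1)$ tends to zero as $n\to\infty$, uniformly in $\nu$.
\end{thm}
\begin{proof}
Let $E_\nu$ be given by the representation $\rho'$ of Proposition~\ref{correct}, for
the matrix $b$ with $\nu(b)=\nu$.

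Choose a maximal tree in the one-skeleton of $W$ which contains maximal trees of both
boundary components. Then every oriented edge defines an element of $\pi_1W$, and
every edge of a boundary component defines an element of the fundamental group of
that component. The tree also joins the two base points. After conjugating $\rho'$ by
the value of $\rho$ on a fixed word, we may assume that this is the path which was
used in defining $\sigma_0$.

We label the edges of $M_0$ by the values of $\rho'$. For each remaining edge, with
one of its orientations, we choose a word in the $g_i$ representing it, and label the
edge by the value of $\rho$ on this word. On $T^3$ we choose words of the form
$g_1^{\theta_1}g_2^{\theta_2}g_3^{\theta_3}$.

The relations of $\pi_1W$ hold for $\rho$ up to $O^\ast(\eps^2)$. Together with
Proposition~\ref{correct}, this gives (\ref{almost}). On $M_0$ there is no error
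term, and on $T^3$ the hypothesis of Lemma~\ref{torus} holds. By
Lemma~\ref{almostflat}, the Chern-Weil integral over $W$ is $O^\ast(\eps^4)$. So
Lemmas \ref{torus} and~\ref{cubic} give
$$\xi(E_\nu)=\xi(A|_{T^3})+O^\ast(\eps^4)
=\pm\frac8{\pi^2}\,\eps^3\big(\tr R+O^\ast(\eps)\big)\,.$$
Since $\eps$ is negligible, $O^\ast(\eps)=o(1)$. Now use Proposition~\ref{bits}, and
orient $M_0$ so that the sign is positive.
\end{proof}

\section{Arbitrary three-manifolds}\label{sec4}

In this section $M$ is a closed connected three-manifold, and constants may depend
on $M$.

\subsection{Positive simplicial volume}

We need the following theorem of Sun \cite{Sun2}. The hyperbolic case is in
\cite{Sun1}.

\begin{thm}[Sun]\label{sun}
Suppose $\|M\|>0$. For every closed connected oriented three-manifold $M_0$, some
finite cover of $M$ admits a map of non-zero degree to $M_0$.
\end{thm}

\begin{lem}\label{transfer}
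Suppose $\|M\|>0$. There are integers $d\geq1$ and $e\neq0$ such that, for every flat
unitary bundle $E$ of rank $r$ on $M_0$ and every $N\geq4d^2r$, we have
$-2de\,\xi(E)\in\CS_N(M)$.
\end{lem}
\begin{proof}
By Theorem~\ref{sun}, and after passing to a further cover, we have a Galois cover
$p:M'\to M$ of degree $d$ and a map $f:M'\to M_0$ of degree $e\neq0$. Let
$E'=p_\ast f^\ast E$, which has rank $dr$. The bundle $p^\ast E'$ is the sum of the
$d$ translates of $f^\ast E$ under the deck group. Hence $d\,\xi(E')=de\,\xi(E)$.

The flat bundle $E''=E'\oplus\ol{E'}$ has holonomy in $SU(2dr)$, and
$-2\cs(E'')=2\xi(E')$. So the sum of $2d$ copies of $E''$ has
$\cs=-2de\,\xi(E)$. Add a trivial bundle to reach rank $N$.
\end{proof}

\begin{lem}\label{upper}
For $G=SU(N)$ and $G=SL_N(\cc)$, the space $\Hom(\pi_1M,G)$ has at most $e^{CN^2}$
connected components.
\end{lem}
\begin{proof}
By Milnor's theorem \cite{Mi}, a subset of $\rr^D$ defined by polynomial equations of
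degree at most $k$ has at most $k(2k-1)^{D-1}$ components. Fix a presentation of
$\pi_1M$, and take the entries of the generators and of their inverses as unknowns.
For $U(N)$ and $GL_N(\cc)$, we have $D=O(N^2)$ and $k=O(1)$. This proves the bound for
these two groups.

Let $T$ be the identity component of $\Hom(\pi_1M,U(1))$. Twisting by characters
makes $T\times\Hom(\pi_1M,SU(N))$ a covering space, of degree $N^{b_1(M)}$, of an open
and closed subset of $\Hom(\pi_1M,U(N))$. This gives the bound for $SU(N)$. The
complex case is the same, with $\cc^\ast$ in place of $U(1)$.
\end{proof}

\begin{thm}\label{positive}
Suppose $\|M\|>0$, and let $G$ be $SU(N)$ or $SL_N(\cc)$. There are constants $c,C>0$
such that for all large $N$
$$e^{cN^2}\leq\#\CS_N(M)\leq\#\pi_0\Hom(\pi_1M,G)\leq e^{CN^2}\,.$$
Moreover, $\CS_N(M)$ contains a non-zero element at distance at most $\exp(-e^{cN})$
from $0$.
\end{thm}
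\begin{proof}
Let $n=\lfloor N/(4d^2h)\rfloor$. By Theorem~\ref{main} and Lemma~\ref{transfer}, the
set $\CS_N(M)$ contains the classes of real numbers
$$-\frac{16de}{\pi^2}\,\eps^3\big(\nu+o(1)\big)\,,\qquad0\leq\nu<2^{n^2}\,.$$
For large $n$ these numbers are distinct, and smaller than $\frac12$ in absolute
value. So they are distinct modulo $\zz$, which proves the first inequality. Taking
$\nu=1$ proves the last assertion.

The second inequality holds because the Chern-Simons invariant, which takes values in
$\cc/\zz$ in the complex case, is constant on connected components \cite{CS}. The
third is Lemma~\ref{upper}.
\end{proof}

\subsection{Graph manifolds}

By the geometrization theorem and \cite{So}, we have $\|M\|=0$ if and only if $M$ is
a graph manifold in the sense of Waldhausen, where connected sums are allowed. See
\cite{BBBMP}. Such a manifold can be cut along finitely many disjoint tori into
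pieces $S^1\times\Sigma$, where $\Sigma$ is a connected oriented surface with
non-empty boundary. As in \cite{KK,Au}, we reduce to the holonomy along these tori.

\begin{thm}\label{graph}
If $\|M\|=0$, there is a constant $C$ such that $\#\CS_N(M)\leq N^{CN}$, for all
$N\geq2$.
\end{thm}
\begin{proof}
As $\xi=-2\cs$, it suffices to count the values of $\xi$ on flat unitary bundles $E$
of rank $N$.

On each cutting torus, split $E$ into $N$ numbered flat line bundles. On a piece
$S^1\times\Sigma$, the holonomy along $S^1$ is central, so that
$E=\bigoplus_\zeta{\mathcal L}_\zeta\boxtimes E_\zeta$. Here ${\mathcal L}_\zeta$ is
the flat line bundle on $S^1$ with holonomy $\zeta$, and $E_\zeta$ is flat on
$\Sigma$. This partitions the lines on the boundary of the piece into blocks, one for
each $\zeta$. A block has equally many lines on each boundary component. Call the
collection of these partitions the \emph{pattern} of $E$. There are $N^{O(N)}$
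patterns.

Fix a pattern. Let $K$ be the group of all ways of assigning $N$ flat unitary line
bundles to each cutting torus, such that in each block

(a) all lines have the same holonomy along $S^1$,

(b) the product of their holonomies along $\partial\Sigma$ is $1$.

\noindent
The bundle $E$ determines a point of $K$. The group $K$ is a closed subgroup of a
torus of dimension $O(N)$, cut out by characters with bounded exponents. The number of
its components is the greatest common divisor of the non-zero minors of maximal size
of the exponent matrix. By Hadamard's inequality, it is $N^{O(N)}$. So we are done, if
$\xi(E)$ depends only on the pattern and the component of $K$.

To see this, define a \emph{model} for a point of $K$ to be a unitary connection on
$M$ which is the prescribed sum of flat lines near the tori, and which has the form
$\bigoplus{\mathcal L}_\zeta\boxtimes E_\beta$ on each piece. The sum is over the
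blocks $\beta$, and $\zeta$ is the common holonomy in (a). The connection $E_\beta$
on $\Sigma$ restricts to the lines of $\beta$ near the boundary. We do not ask it to
be flat, but only that its curvature satisfy $\int_\Sigma\tr F=0$. Thus $E$ is a
model.

A model can be continued along any smooth path in $K$. Indeed, extend the variation of
the boundary data smoothly to each $E_\beta$. By (b), the integral $\int_\Sigma\tr F$
stays in $2\pi i\zz$, so it stays zero. Also, two models for the same point have
bundles $E_\beta$ of equal rank and equal relative degree. These are isomorphic
relative to the boundary, and linear interpolation gives a path of models.

It remains to check that $\xi$ is constant along a path of models. The curvature
vanishes near the tori, so $\int\tr(\dot A\wedge F)$ can be computed on each piece
separately, in any gauge. In a product gauge, the summand of a block has
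$\dot A=i\alpha+\dot A_\beta$ and $F=F_\beta$, where $\alpha$ is a real one-form on
$S^1$, and $\dot A_\beta$ and $F_\beta$ come from $\Sigma$. The form
$\tr(\dot A_\beta\wedge F_\beta)$ vanishes for reasons of degree. The other term
contributes $i\int_{S^1}\alpha\cdot\int_\Sigma\tr F_\beta=0$.
\end{proof}

\begin{cor}
A closed connected oriented three-manifold $M$ has positive simplicial volume if and
only if
$$\limsup_{N\to\infty}\frac{\log\#\CS_N(M)}{N^2}>0\,.$$
\end{cor}
\begin{proof}
This follows from Theorems \ref{positive} and~\ref{graph}.
\end{proof}

\end{document}
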